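# Finite templates determine the codegree Turán density of 3-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the codegree Turán density of every family of 3-graphs is attained, up to an error ε, by a finite random construction whose description has size polynomial in 1/ε, independently of the family. This is the codegree counterpart of Lamaison's palette theorem, and it makes the density computable. We use it to determine the codegree Turán densities of the tight cycles $C_5$, $C_7$, $C_8$ and of $F_{3,3}$. We also find the asymptotics for large stars and give a computer-free proof of Nagle's conjecture. The analogous structure theorem is false in every uniformity $k\ge4$.

## 1. Introduction

The minimum codegree of a $k$-graph is the least number of edges containing a set of $k-1$ vertices. Let $\mathcal F$ be a family of $k$-graphs, each with at least one edge. Its *codegree Turán density* $\gamma(\mathcal F)$ is the limit of $1/n$ times the largest minimum codegree of an $\mathcal F$-free $k$-graph on $n$ vertices. The limit exists [18].

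Ding, Liu, Wang and Yang [7] proved that a 3-graph with $\gamma(F)=0$ has uniform Turán density $\pi_u(F)=0$. The inequality $\pi_u\le\gamma$ fails in general [6]. The 3-graphs with $\gamma(F)=0$ have since been characterized [6, 14, 20], and every number in $[0,1)$ is the codegree density of some family [12].

For positive densities the two theories are at different stages. Lamaison [15] proved that $\pi_u(F)$ is determined by finite objects called palettes. This theorem underlies both recent proofs that $\pi_u(K_4^{(3)})=1/2$ [3, 13]. To my knowledge, no such reduction was known for $\gamma$. Blowing up a finite example does not work, because two copies of one vertex have codegree zero. We show that finite constructions nevertheless suffice.

### Templates

An *$(N,m)$-template* $\mathcal T$ has a set $[N]$ of *types* and a set $[m]$ of *labels*. It consists of:

- for each set of three types $i,j,k$, a set $T_{ijk}$ of labellings of the pairs $ij,ik,jk$;
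- for each ordered pair of distinct types $i,j$, a loopless digraph $P_{ij}\subseteq[m]^2$.

Suppose that a vertex set is linearly ordered, each vertex $v$ has a type $\tau(v)$, and each pair $uv$ with distinct types has a label $\lambda(uv)$. A triple is *allowed* in exactly two cases:

- it has distinct types $i,j,k$ and its labelling lies in $T_{ijk}$;
- it is $uu'v$, where $u<u'$ have type $i$, the vertex $v$ has type $j\ne i$, and $(\lambda(uv),\lambda(u'v))\in P_{ij}$.

A 3-graph is *$\mathcal T$-colourable* if some order, types and labels make all its edges allowed. The template is *$\mathcal F$-free* if no member of $\mathcal F$ is $\mathcal T$-colourable. Colourings pull back along homomorphisms.

Let $\mu$ be the uniform probability measure on $[m]$ or $[m]^2$. Let $T_{ijk}(\alpha)\subseteq[m]^2$ be the set of labellings of $ik,jk$ that complete the label $\alpha$ on $ij$ to a member of $T_{ijk}$. Put
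$$d(i)=\frac1N\sum_{j\ne i}\mu(P_{ij}),\qquad d(i,j,\alpha)=\frac1N\sum_{k\ne i,j}\mu(T_{ijk}(\alpha)).$$
The *value* $\delta(\mathcal T)$ is the minimum of all these numbers.

**Theorem 1.** Let $\mathcal F$ be any family of 3-graphs as above.

1. Every $\mathcal F$-free template has value at most $\gamma(\mathcal F)$.
2. Let $0<\varepsilon<1/2$ and $m=\lceil2/\varepsilon\rceil$. Let $N\ge8/\varepsilon$ satisfy $2N^2m\,e^{-\varepsilon^2N/8}\le1$. Then some $\mathcal F$-free $(N,m)$-template has value at least $\gamma(\mathcal F)-\varepsilon$.

In particular, $\gamma(\mathcal F)$ is the supremum of the values of the $\mathcal F$-free templates.

One can take $N=O(\varepsilon^{-2}\log(1/\varepsilon))$. Checking all templates and colourings therefore computes $\gamma(F)$ to within $\varepsilon$ in time $2^{\mathrm{poly}(|V(F)|,1/\varepsilon)}$.

### Applications

The tight cycle $C_\ell$ has $\ell$ cyclically ordered vertices, and its edges are the consecutive triples. If $3\mid\ell$, it is tripartite and has density zero. For $3\nmid\ell$ and $\ell\ge10$, Piga, Sanhueza-Matamala and Schacht [19] and Ma [17] proved $\gamma(C_\ell)=1/3$. This left the lengths $4,5,7,8$. For $C_5$, the best upper bound I know is a flag algebra bound of about $0.40$ [1].

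**Theorem 2.** $\gamma(C_\ell)=1/3$ for every $\ell\ge5$ not divisible by $3$.

The 3-graph $F_{3,3}$ consists of an edge $abc$ and the nine triples with one vertex in $\{a,b,c\}$ and two in $\{x,y,z\}$. Its codegree density was known to lie between $1/2$ and about $0.60$ [1].

**Theorem 3.** $\gamma(F_{3,3})=1/2$.

The star $S_k$ has a centre, $k$ leaves, and all triples containing the centre. Falgas-Ravry [10] showed $\gamma(S_k)\ge1-(3+o(1))/k$. Turán's theorem applied to a link gives $\gamma(S_k)\le1-1/(k-1)$. We show that the correct constant is $3$, as it is for $\pi_u$ [16].

**Theorem 4.** For $k\ge3$,
$$1-\frac3{k-1}\le\gamma(S_k)\le1-\frac3{k+9\sqrt k}.$$

We also give a short proof of Nagle's conjecture $\gamma(K_4^{(3)-})=1/4$, which was first proved with flag algebras [11].

Finally, Theorem 1 is special to 3-graphs. Templates for $k$-graphs are defined in Section 6. A $k$-graph is *linear* if any two edges share at most one vertex.

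**Theorem 5.** For every $k\ge4$ and $0<\varepsilon<1$, there is a linear $k$-graph $F$ with $\gamma(F)\ge1/4$ that is colourable by every $k$-uniform template of value greater than $\varepsilon$.

The Czygrinow–Nagle conjecture [5], that $\gamma(K_4^{(3)})=1/2$, is not settled here. It is now the only open case among 3-uniform tight cycles, and Theorem 1 turns it into an equivalent statement about finite templates.

## 2. Proof of Theorem 1

For part 1, take $n$ vertices of each type, order them, and label the pairs of distinct types independently and uniformly. Let $H$ consist of all allowed triples. Then $H$ is $\mathcal F$-free.

Fix a pair of vertices and condition on its label, if it has one. Vertices of the remaining types extend it to an edge independently, and the expected number that do so is at least $\delta(\mathcal T)Nn$. Hoeffding's inequality and a union bound give minimum codegree at least $(\delta(\mathcal T)-o(1))Nn$ with high probability. This proves part 1.

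For part 2, write $\gamma=\gamma(\mathcal F)$. We use two known results.

**Hypergraph limits** (Elek–Szegedy [8]). Every sequence of 3-graphs of growing order has a subsequence $H_n$ and a measurable $W:[0,1]^6\to[0,1]$ with the following properties. The function $W(x_1,x_2,x_3,y_{12},y_{13},y_{23})$ is invariant under permuting the indices $1,2,3$. For every 3-graph $F$, the homomorphism density $t(F,H_n)$ tends to
$$t(F,W)=\int\prod_{uvw\in E(F)}W(x_u,x_v,x_w,y_{uv},y_{uw},y_{vw})\,dx\,dy .$$

**Box theorem** (Erdős [9]). For all $N,f$ and $c>0$ there is $R$ such that every subset of $[R]^N$ of density at least $c$ contains a product of $N$ sets of size $f$.

The idea is to represent each type by a sequence of points converging very quickly to an anchor. Seen from one point of the sequence, all later points behave like the anchor. The neighbourhood of a pair within a type then depends only on its first vertex, so the box theorem can make these neighbourhoods uniform without losing density.

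### Step 1: a limit object

Let $W$ be a limit of $\mathcal F$-free 3-graphs $H_n$ whose normalized minimum codegrees tend to $\gamma$. Then $t(F,W)=0$ for all $F\in\mathcal F$. Define
$$D(x_1,x_2,y_{12})=\int W\,dx_3\,dy_{13}\,dy_{23}.$$
Consider the 3-graph formed by $r$ edges through a common pair. Its density in $W$ is the $r$th moment of $D$. Its density in $H_n$ is the $r$th moment of the normalized codegree of a random pair. These codegrees therefore converge in distribution to $D$, and so $D\ge\gamma$ almost everywhere.

Replacing $W$ by the indicator of $\{W>0\}$ preserves both conclusions. We may thus assume that $W$ is $\{0,1\}$-valued. Choose $\{0,1\}$-valued functions $W_s$, constant on dyadic cubes of side $2^{-s}$, such that the measure $\eta_s$ of $\{W\ne W_s\}$ tends to zero.

Fix $f$. We will find a template of value at least $\gamma-\varepsilon$ that colours no member of $\mathcal F$ with at most $f$ vertices. This suffices, because the number $K$ of $(N,m)$-templates is finite, so one template works for arbitrarily large $f$.

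### Step 2: random templates

Take $R$ from the box theorem with $c=1/(4K)$. Choose integers $0=s_1<\dots<s_{R+1}$ such that
$$2^{s_r+1}\eta_{s_{r+1}}\le\frac1{4(NRm)^3}\qquad(1\le r\le R).\tag{1}$$
An *$s$-copy* of a point is a uniformly random point of the dyadic interval of length $2^{-s}$ containing it.

Take independent uniform *base variables* $a_i,b_i,y_{ij}^\alpha\in[0,1)$, indexed by types $i$, unordered pairs of types $ij$, and labels $\alpha$. Let $V=[N]\times[R]$, where $(i,r)$ has type $i$. Given the base variables, choose the following independently:

- for $v=(i,r)$, an $s_r$-copy $x_v$ of $a_i$;
- for distinct $u,v\in V$ of the same type $i$, an $s_{R+1}$-copy $y_{uv}$ of $b_i$;
- for $u,v\in V$ of types $i\ne j$ and each label $\alpha$, an $s_{R+1}$-copy $y_{uv}^\alpha$ of $y_{ij}^\alpha$.

A *transversal* is a tuple $\mathbf v=(v_1,\dots,v_N)$ with $v_i$ of type $i$. It defines a template $\mathcal T(\mathbf v)$ by
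$$T_{ijk}=\{(\alpha,\beta,\rho):W(x_{v_i},x_{v_j},x_{v_k},y_{ij}^\alpha,y_{ik}^\beta,y_{jk}^\rho)=1\},$$
$$P_{ij}=\{(\alpha,\beta):\alpha\ne\beta,\ W(x_{v_i},a_i,x_{v_j},b_i,y_{ij}^\alpha,y_{ij}^\beta)=1\}.$$
Call $\mathbf v$ *good* if $\delta(\mathcal T(\mathbf v))\ge\gamma-\varepsilon$.

Fix $\mathbf v$. The law of $(x_{v_i},a_i,b_i)$ is absolutely continuous, so $D(x_{v_i},a_i,b_i)\ge\gamma$ almost surely. Given these three variables, the numbers $\mu(P_{ij})$ for $j\ne i$ are independent, and each has mean at least $(1-1/m)\gamma$. Similarly, given $x_{v_i},x_{v_j},y_{ij}^\alpha$, the numbers $\mu(T_{ijk}(\alpha))$ for $k\ne i,j$ are independent, and each has mean at least $\gamma$.

Thus each $d(i)$ and $d(i,j,\alpha)$ has conditional mean at least $\gamma-3\varepsilon/4$. By Hoeffding's inequality, it is below $\gamma-\varepsilon$ with probability at most $e^{-\varepsilon^2N/8}$. There are at most $N^2m$ such numbers, so $\mathbf v$ is good with probability at least $1/2$. Hence the following event has probability at least $1/3$.

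**(A)** At least a quarter of all transversals are good.

### Step 3: replacing base variables by copies

Consider the next event.

**(B)** For all $u,v,w\in V$ of distinct types $i,j,k$ and all labels $\alpha,\beta,\rho$,
$$W(x_u,x_v,x_w,y_{uv}^\alpha,y_{uw}^\beta,y_{vw}^\rho)=W(x_u,x_v,x_w,y_{ij}^\alpha,y_{ik}^\beta,y_{jk}^\rho).\tag{2}$$
Moreover, for all $u=(i,r)$ and $u'=(i,r')$ with $r<r'$, all $v$ of type $j\ne i$, and all $\alpha\ne\beta$,
$$W(x_u,x_{u'},x_v,y_{uu'},y_{uv}^\alpha,y_{u'v}^\beta)=W(x_u,a_i,x_v,b_i,y_{ij}^\alpha,y_{ij}^\beta).\tag{3}$$

The two argument vectors in (3) lie in the same dyadic cube of side $2^{-s_{r+1}}$. In each vector, the first two coordinates are uniform subject to sharing a dyadic interval of length $2^{-s_r}$. The other four are uniform, and independent of these and of each other. Each vector therefore has probability density at most $2^{s_r}$. Comparing $W$ with $W_{s_{r+1}}$ shows that (3) fails with probability at most $2^{s_r+1}\eta_{s_{r+1}}$.

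Likewise, (2) fails with probability at most $2\eta_{s_{R+1}}$. There are at most $(NRm)^3$ identities, so (1) shows that (B) has probability at least $3/4$.

Given the base variables, the copies are independent and uniform on intervals. Since $t(F,W)=0$ for $F\in\mathcal F$, the following holds almost surely.

**(C)** No $F\in\mathcal F$ can be placed injectively on $V$, with one variable $y_{uv}$ or $y_{uv}^\alpha$ selected for each pair, so that $W$ equals $1$ on every edge of $F$.

### Step 4: conclusion

Fix an outcome satisfying (A), (B) and (C). Some template $\mathcal T$ of value at least $\gamma-\varepsilon$ equals $\mathcal T(\mathbf v)$ for at least a $1/(4K)$ proportion of transversals. By the box theorem, there are sets $I_i$ of $f$ vertices of type $i$ such that $\mathcal T(\mathbf v)=\mathcal T$ throughout $I_1\times\dots\times I_N$.

Suppose that some $F\in\mathcal F$ with at most $f$ vertices is $\mathcal T$-colourable. Place its vertices of type $i$ in $I_i$, so that their order agrees with the order of second coordinates. Select $y_{uv}^{\lambda(uv)}$ for each pair of distinct types.

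If an edge has three distinct types, extend it to a transversal in the box and apply (2). If an edge is $uu'v$ with $u<u'$ of the same type, extend $u,v$ to a transversal in the box and apply (3). In both cases $W$ equals $1$ on the edge. This contradicts (C). ∎

## 3. The 3-graph $F_{3,3}$

We need the weighted form of a theorem of Brown and Harary [2].

**Lemma 6.** Let a loopless digraph contain no transitive tournament on $k\ge2$ vertices. If its vertices have nonnegative weights $w_v$ with sum $X$, then
$$\sum_{u\to v}w_uw_v\le\Big(1-\frac1{k-1}\Big)X^2 .$$

*Proof.* We may assume $X=1$. The case $k=2$ is trivial. For $k\ge3$, let $S$ be an out-neighbourhood of maximum weight $\Delta$. The arcs starting outside $S$ contribute at most $\Delta(1-\Delta)$, and so do the arcs leaving $S$. By induction, the arcs inside $S$ contribute at most $(1-\frac1{k-2})\Delta^2$. The total is at most $2\Delta-\frac{k-1}{k-2}\Delta^2\le\frac{k-2}{k-1}$. ∎

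*Proof of Theorem 3.* In any 2-colouring of the vertices of $F_{3,3}$, two of $x,y,z$ have the same colour, and this forces a monochromatic edge. Hence the triples meeting both halves of a balanced bipartition give $\gamma(F_{3,3})\ge1/2$.

Now take an $F_{3,3}$-free template. Call a set of types *independent* if all $T_{ijk}$ and $P_{ij}$ with indices in that set are empty. Let $I$ be a largest independent set, let $i\in I$, and put $J=\{j:\mu(P_{ij})>1/2\}$. Then $I\cap J=\varnothing$.

By Lemma 6, each $P_{ij}$ with $j\in J$ contains a transitive triangle. If $J$ were not independent, we could colour the edge $abc$ using types in $J$. We could then give $x<y<z$ type $i$ and label their pairs with $a,b,c$ using these triangles, which would colour $F_{3,3}$. So $J$ is independent and $|J|\le|I|$. Therefore
$$N\,d(i)\le|J|+\tfrac12(N-|I|-|J|)\le N/2 .$$
Theorem 1 completes the proof. ∎

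## 4. Tight cycles

For the lower bound we use the standard construction. Take three equal parts and all triples of the form $V_iV_iV_{i+1}$, for $i\in\mathbb Z_3$. The minimum codegree is $n/3-1$. Edges sharing a pair have the same form, so every tight cycle has length divisible by $3$.

Repeating three consecutive vertices gives a homomorphism $C_{\ell+3}\to C_\ell$. By Theorem 1, it remains to show that $C_5$-free templates and $C_7$-free templates have value at most $1/3$.

### Notation

In a digraph, a vertex is a *tail* if an arc starts there, and a *head* if an arc ends there. It is *active* if it is a tail or a head, and *inner* if it is both.

Fix a type $z$. A *spoke at $z$* is a pair $(x,\beta)$ of a type $x\ne z$ and a label. We define a digraph $D_z$ and a graph $L_z$ on the spokes.

- In $D_z$, put $(x,\beta)\to(x,\beta')$ when $(\beta,\beta')\in P_{zx}$. The words tail, head, active and inner, applied to spokes, refer to $D_z$.
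- In $L_z$, for $x\ne y$, put $(x,\beta)\sim(y,\rho)$ if some member of $T_{zxy}$ has $\beta$ on $zx$ and $\rho$ on $zy$. Also put $(x,\beta)\sim(x,\beta')$ if $P_{xz}$ has an arc between $\beta$ and $\beta'$.

If $u$ has type $z$ and $v$ does not, write $\sigma(u,v)=(\tau(v),\lambda(uv))$. For $u<u'$ of type $z$, the triple $uu'v$ is allowed exactly when $\sigma(u,v)\to\sigma(u',v)$. If $\sigma(u,v)\sim\sigma(u,w)$, then $uvw$ becomes allowed after a suitable choice of $\lambda(vw)$, or of the order of $v,w$ when their types agree.

In $C_\ell$ with $\ell\ge5$, a pair at cyclic distance two lies in only one edge. Its label can be chosen to suit that edge, and we do this without further comment.

If $D_z$ has no inner vertex, then the tails and heads of each $P_{zx}$ are disjoint, so $\mu(P_{zx})\le1/4$. Thus, in a template of value greater than $1/4$, every $D_z$ contains a directed walk of length two.

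### The 5-cycle

**Lemma 7.** In a $C_5$-free template, the following hold at every type $z$.

(a) No edge of $L_z$ joins a tail to a head.

(b) A spoke lying on a directed walk of length two in $D_z$ has no active neighbour in $L_z$.

(c) Let $c\ne x$, and let $\alpha,\alpha'$ be joined by an arc of $P_{zc}$ in either direction. If $(c,\alpha)\sim(x,\beta)$ and $(c,\alpha')\sim(x,\beta')$, it cannot happen that $\beta$ is a tail and $\beta'$ is a head of $P_{xz}$.

*Proof.* Let $p\sim q$. Consider the cycle $u_1u_2vu_3w$, where the $u_i$ have type $z$. Set
$$\sigma(u_3,v)=p,\quad\sigma(u_3,w)=q,\quad\sigma(u_2,v)=p',\quad\sigma(u_1,w)=q'.$$
Each row below would give a colouring of this cycle.

| Order | Condition on $p,p'$ | Condition on $q,q'$ |
|---|---|---|
| $u_1<u_3<u_2$ | $p\to p'$ | $q'\to q$ |
| $u_3<u_2<u_1$ | $p\to p'$, with $p'$ a tail | $q\to q'$ |
| $u_1<u_2<u_3$ | $p'\to p$, with $p'$ a head | $q'\to q$ |

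The first row proves (a), and hence (b) for the middle vertex of a walk. The other two rows, together with (a), prove (b) for its first and last vertices.

For (c), use the cycle $uvu'w'w$ with types $z,c,z,x,x$. Put $w<w'$, and order $u,u'$ according to the arc between $\alpha$ and $\alpha'$. Labelling $uv,u'v,uw,u'w'$ by $\alpha,\alpha',\beta,\beta'$ would give a colouring. ∎

Suppose that a $C_5$-free template has value $\delta>1/3$. By averaging, choose a type $z$ with
$$\frac1N\sum_{x\ne z}\mu(P_{xz})\ge\delta.\tag{4}$$
Let $\omega\ge2$ be the clique number of the underlying graph of $D_z$. Choose a clique $(c,\alpha_1),\dots,(c,\alpha_\omega)$ in which every vertex lies on a directed walk of length two. If $\omega\ge3$, any maximum clique works, since every tournament has a Hamilton path. If $\omega=2$, take an arc of such a walk. Put $\theta=\omega/(\omega-1)\in(1,2]$.

Fix $x\ne z$, and write $P=P_{zx}$ and $Q=P_{xz}$. Let $U_i=\{\beta:(c,\alpha_i)\sim(x,\beta)\}$ if $x\ne c$, and let $U_i=\varnothing$ if $x=c$. We claim that
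$$\frac1\omega\sum_i\mu(U_i)+\theta\mu(P)+\frac{\mu(Q)}\theta\le1.\tag{5}$$

Let $S$ be the set of active labels of $P$. Split it into the set $S_0$ of inner labels, the set $S_+$ of other tails, and the set $S_-$ of other heads. Denote the measures of these sets by $s,s_0,s_+,s_-$. Lemma 6, applied inside $S_0$, gives
$$\mu(P)\le s_0^2/\theta+s_0(s_++s_-)+s_+s_-.$$
By (a), every arc of $Q$ inside $S$ lies inside $S_+$ or inside $S_-$. As $\theta\le2$, it follows that
$$\theta\mu(P)+\mu(Q\cap S^2)\le s^2.\tag{6}$$

By (c), either the set of tails of $Q$ or the set of heads of $Q$ meets at most one $U_i$. Call that set $Z$, and put $t=\mu(Z\setminus S)$. By (b), every $U_i$ avoids $S$. Hence
$$\frac1\omega\sum_i\mu(U_i)\le1-s-t/\theta.\tag{7}$$
Classify the arcs of $Q$ by their start if $Z$ is the set of tails, and by their end otherwise. This gives
$$\mu(Q)\le t+s(1-s)+\mu(Q\cap S^2).\tag{8}$$
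Since $\theta\ge1$, inequalities (6)–(8) imply (5).

Now sum (5) over $x$ and divide by $N$. The three terms contribute at least $\delta$, $\theta\delta$ and $\delta/\theta$, by $d(z,c,\alpha_i)\ge\delta$, by $d(z)\ge\delta$ and by (4), respectively. Thus
$$1\ge(1+\theta+1/\theta)\delta\ge3\delta,$$
a contradiction.

### The 7-cycle

Suppose that a $C_7$-free template has value $\delta>1/3$.

**Lemma 8.** The following hold at every type $z$.

(a) No edge of $L_z$ joins two active spokes.

(b) No label is both active in $P_{zx}$ and inner in $P_{xz}$.

(c) The spokes having an inner neighbour in $L_z$ form an independent set of $L_z$.

*Proof.* Call spokes $p,q$ *linked* if $p\sim q$, or if $p=q=(x,\beta)$ with $\beta$ inner in $P_{xz}$. In either case, the edges $uvw$ and $vwu'$ can be coloured with $u,u'$ of type $z$, $\sigma(u,v)=p$ and $\sigma(u',w)=q$.

For (a) and (b), suppose that two active spokes $p,q$ are linked. Consider the cycle $u_1u_2tu_3u_4vw$, where the $u_i$ have type $z$. Colour $u_4vw$ and $vwu_1$ as above, with $\sigma(u_4,v)=p$ and $\sigma(u_1,w)=q$. To finish the colouring, it suffices to choose $r=\sigma(u_2,t)$ and $r'=\sigma(u_3,t)$ so that:

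- $r$ and $r'$ are joined by an arc, in either direction;
- one of $q,r$ is a tail and the other is a head;
- one of $p,r'$ is a tail and the other is a head.

Indeed, the resulting order requirements concern only the path $u_1u_2u_3u_4$, so they are consistent. A directed walk of length two contains an arc between two tails and an arc between two heads, and every arc joins a tail to a head. So $r,r'$ can always be chosen, a contradiction.

For (c), suppose that $p\sim p'\sim q'\sim q$ with $p,q$ inner. Use the cycle $u_1u_2vv'u_3w'w$, where the $u_i$ have type $z$ and $u_1<u_2$. Set
$$\sigma(u_2,v)=p,\quad\sigma(u_3,v')=p',\quad\sigma(u_3,w')=q',\quad\sigma(u_1,w)=q.$$
All edges can be allowed, since $p$ is a head, $q$ is a tail, the pairs $p,p'$ and $q',q$ are linked, and $p'\sim q'$. Any further order requirements concern only the path $vv'w'w$. This colours $C_7$, a contradiction. ∎

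Let $A_{zx}$ be the set of active labels of $P_{zx}$. Let $B_{zx}$ be its set of inner labels if some arc joins two inner labels, and let $B_{zx}=\varnothing$ otherwise. Write $a_{zx},b_{zx}$ for the measures of these sets. We have
$$\mu(P_{zx})\le(a_{zx}+2b_{zx})/3.\tag{9}$$
To see this, define $s_0,s_+,s_-$ as before. If $B_{zx}=\varnothing$, then $\mu(P_{zx})\le s_+s_0+s_0s_-+s_+s_-\le a_{zx}/3$. Otherwise $\mu(P_{zx})\le s_0+s_+s_-\le b_{zx}+(a_{zx}-b_{zx})/4$.

By Lemma 8(b), the number $h_{zx}=1-a_{zx}-b_{xz}$ is the measure of the complement of $A_{zx}\cup B_{xz}$. Define
$$a_z=\frac1N\sum_{x\ne z}a_{zx},\qquad b_z=\frac1N\sum_{x\ne z}b_{zx},\qquad b_z'=\frac1N\sum_{x\ne z}b_{xz}.$$
By (9) and the definitions,
$$a_z+2b_z>1,\qquad a_z\ge b_z,\qquad a_z+b_z'\le1,\qquad\sum_zb_z=\sum_zb_z'.\tag{10}$$

Suppose that $b_{zc}>0$. An arc of $P_{zc}$ inside $B_{zc}$ gives an edge of $L_c$. By Lemma 8(c), there is therefore $\alpha\in B_{zc}$ such that $(z,\alpha)$ has no inner neighbour in $L_c$.

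Consider a member of $T_{zcx}$ with labels $\alpha,\beta,\rho$ on $zc,zx,cx$. The choice of $\alpha$ gives $\rho\notin B_{cx}$. Lemma 8(a) at $z$ gives $\beta\notin A_{zx}$. If $\beta\in B_{xz}$, then Lemma 8(a) at $x$ also gives $\rho\notin A_{xc}$. Consequently,
$$\delta N\le\sum_{x\ne z,c}\big(h_{zx}(1-b_{cx})+b_{xz}h_{xc}\big).$$

Multiply by $b_{zc}$ and sum over $z\ne c$. The sums of $b_{zc}b_{cx}h_{zx}$ and of $b_{xz}b_{zc}h_{xc}$ over distinct $z,c,x$ are equal, so they cancel. We obtain
$$\delta\sum_zb_z\le\sum_zb_z(1-a_z-b_z').$$
Since $\delta>1/3$ and $\sum b_z=\sum b_z'$, this implies
$$\sum_z\Big[b_z\big(a_z-\tfrac13\big)+b_z'\big(b_z-\tfrac13\big)\Big]\le0.$$

However, (10) makes every summand positive. If $b_z\ge1/3$, then $a_z>1/3$ and this is immediate. If $b_z<1/3$, then $b_z'\le1-a_z$ shows that the summand is at least $(a_z+2b_z-1)/3>0$. This contradiction proves Theorem 2. ∎

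## 5. Stars

*Proof of Theorem 4.* For the lower bound, give every ordered pair $(u,v)$ an independent uniform colour in $[k-1]$. Include a triple when, at each of its vertices, the two outgoing pairs have different colours. Every link is $(k-1)$-colourable. With high probability, the minimum codegree is $((1-\frac1{k-1})^3-o(1))n$.

For the upper bound, put $M=\lceil\sqrt k\rceil$. By Theorem 1, it suffices to consider an $S_k$-free template with $N>M$. Write its value as $1-\xi$. For distinct types $a,b,c$, let $g_{abc}(\alpha)$ be the proportion of labels $\beta$ with $(b,\alpha)\not\sim(c,\beta)$ in $L_a$.

Choose distinct types $a,b,c$ and labels on their three pairs uniformly at random. Let $\alpha$ be the label on $ab$, and write $g=g_{abc}(\alpha)$. Let $E_a$ be the event that the two resulting spokes at $a$ are not adjacent, and define $E_b,E_c$ similarly. Each of these events implies that the labelling is not in $T_{abc}$. Their union therefore has probability at most $\xi$.

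Given the types and $\alpha$, the events $E_a$ and $E_b$ are independent. Hence $\Pr(E_a\cap E_b)=\mathbb E[g_{abc}(\alpha)g_{bac}(\alpha)]\le\mathbb Eg^2$. Inclusion–exclusion now gives
$$\mathbb Eg\le\xi,\qquad\mathbb E[g(1-g)]\le\xi/3.\tag{11}$$

Next choose distinct types $a,b_1,\dots,b_M$ uniformly at random. Form a digraph on the spokes $(b_i,\alpha)$ at $a$. Within type $b_i$, use the arcs of $P_{b_ia}$. Between different types, use both orientations of each edge of $L_a$. A transitive tournament on $k$ vertices would colour $S_k$, because each pair of leaves lies in only one edge.

Give the spoke $(b_i,\alpha)$ the weight
$$\frac1{Mm}\prod_{j\ne i}\big(1-g_{ab_ib_j}(\alpha)\big).$$
By (11), the total weight $X$ satisfies $\mathbb EX\ge1-(M-1)\xi$.

Let $Y$ be the sum of the products of weights over all ordered pairs that are not arcs, including diagonal pairs. Pairs of different types contribute at most $\mathbb E[g(1-g)]\le\xi/3$ to $\mathbb EY$. Pairs of the same type contribute at most $\xi/M$, because $d(b)\ge1-\xi$ for every type $b$. On the other hand, Lemma 6 gives $Y\ge X^2/(k-1)\ge(2X-1)/(k-1)$. Therefore
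$$1\le\xi\Big(\frac{k-1}3+\frac{k-1}M+2(M-1)\Big)\le\xi\Big(\frac k3+3\sqrt k\Big).\qquad∎$$

The star $S_3$ is $K_4^{(3)-}$. The next result is due to Falgas-Ravry, Pikhurko, Vaughan and Volec [11]; only the proof is new.

**Proposition 9.** $\gamma(K_4^{(3)-})=1/4$.

*Proof.* The cyclic triangles of a random tournament give the lower bound. For the upper bound, take two types $z,x$ of an $S_3$-free template, and write $P=P_{zx}$ and $Q=P_{xz}$. It suffices to show $\mu(P)+\mu(Q)\le1/2$, since the numbers $d(i)$ then have average at most $1/4$.

Neither digraph contains a transitive triangle. Also, no arc of $Q$ joins two tails of $P$ or two heads of $P$, since this would colour the edges $uvv',uu'v,uu'v'$. The same holds with $P$ and $Q$ exchanged.

Let $w(\alpha,\beta)$ count the arcs of $P$ and $Q$ between $\alpha$ and $\beta$. A double arc of one digraph excludes arcs of the other on that pair, so $w\le2$. We claim that $w(\alpha,\beta)=w(\alpha,\rho)=2$, with $\beta\ne\rho$, implies $w(\beta,\rho)=0$. A label that is inner in either digraph cannot lie in a pair carrying arcs of both. Up to symmetry, this leaves three cases.

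- Both pairs are double arcs of $P$. A $P$-arc between $\beta,\rho$ would create a transitive triangle, and a $Q$-arc would join two tails of $P$.
- The pair $\alpha\beta$ is a double arc of $P$, and $\alpha\rho$ is a double arc of $Q$. Then $\rho$ is inactive in $P$ and $\beta$ is inactive in $Q$.
- Both pairs carry one arc of each digraph. If $\alpha$ is a tail of $P$, then neither $\beta$ nor $\rho$ is, and likewise for heads. So no $P$-arc joins $\beta,\rho$, and by symmetry no $Q$-arc does.

Now maximize $\sum_{\alpha<\beta}w(\alpha,\beta)t_\alpha t_\beta$ over probability vectors $t$, choosing a maximizer with minimal support. The uniform vector gives $\mu(P)+\mu(Q)$. All pairs in the support have $w\ge1$, since otherwise we could shift all the weight of one label to the other without loss. By the claim, the pairs in the support with $w=2$ form a matching. The maximum is thus at most $\sum_{\alpha<\beta}t_\alpha t_\beta+\frac12\sum_\alpha t_\alpha^2=\frac12$. ∎

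## 6. Higher uniformities

A *$k$-uniform template* has types $[N]$, labels $[m]$, and a rule. In a colouring, the vertices receive types and a linear order along which the types are nondecreasing. Every set of size between $2$ and $k-1$ receives a label. The rule decides whether a $k$-set is allowed from its sequence of types and the labels of its subsets, indexed by their positions within the set.

The *value* of the template is the upper limit of the normalized minimum codegrees of large $k$-graphs having a colouring with equal type classes. This includes all constructions with random labels.

*Proof of Theorem 5.* Put $L=\lceil2/\varepsilon\rceil!$.

**The forbidden $k$-graph.** For large $n$ there is a linear $k$-graph $F$, with parts $A_j$ of size $n$ for $j\in\mathbb Z_L$, such that:

1. every edge has $k-1$ vertices in some $A_j$ and one in $A_{j+1}$;
2. if $S_1,S_2,S_3\subseteq A_j$ and $S_4\subseteq A_{j+1}$ are disjoint sets of size at least $n/256$, then some edge has $k-3$ vertices in $S_3$ and one in each of $S_1,S_2,S_4$.

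To construct it, include each $k$-set of the form in property 1 independently with probability $Cn^{1-k}$, where $C$ is a large constant. There are at most $L8^n$ choices in property 2. By Chernoff's bound, with high probability each has at least $n$ suitable edges. The expected number of pairs of edges sharing at least two vertices is $O(1)$. Deleting one edge from each such pair gives $F$.

**Templates colour $F$.** Given a template of value greater than $\varepsilon$, draw an arc $i\to j$ if some allowed set has $k-1$ vertices of type $i$ and one further vertex of type $j$. Loops are permitted. Every out-degree is at least $\varepsilon N$.

Chvátal and Szemerédi [4] proved that a digraph on $N$ vertices with minimum out-degree $d\ge1$ has a directed cycle of length at most $2N/(d+1)$. Our digraph therefore has a closed walk of length $L$. Assign its types to the parts $A_j$. Since $F$ is linear, labels can be chosen separately in each edge, so $F$ is colourable.

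**An $F$-free construction.** We use first differences of binary strings, as in the Erdős–Hajnal stepping-up method. Take two sides, each a copy of $\{0,1\}^d$. For distinct strings $u,v$, let $\Delta(u,v)$ be the first coordinate where they differ. On the pairs of a set $U$ of at least three strings, $\Delta$ takes at least two values. Let $s(U)<t(U)$ be the two smallest.

The edges of $H$ are:

- all $k$-sets with at least two vertices on each side;
- all sets $U\cup\{w\}$, where $U$ consists of $k-1$ vertices on one side, $w$ is on the other, and $w_{s(U)}\ne w_{t(U)}$.

For large $d$, the minimum codegree is $|V(H)|/4$.

Suppose that $F\subseteq H$. Choose $A_j'\subseteq A_j$ of size at least $n/2$ lying on one side. Let $M_j(r)$ be the largest number of strings in $A_j'$ with a common prefix of length $r$. Then $M_j(r+1)\ge M_j(r)/2$ and $M_j(d)=1$.

Let $r^*$ be least such that $M_j(r^*)<n/128$ for some $j$, and fix this $j$. By minimality, some set $S_4\subseteq A_{j+1}'$ of size at least $n/256$ has a common prefix $\pi$ of length $r^*$.

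Put $B_0=A_j'$. Split $B_{r-1}$ by the $r$th digit and let $B_r$ be a largest class. Set $r_0=0$, and for $h=1,2,3$ let $r_h$ be least with $|B_{r_h}|<n/(2\cdot4^h)$. Then $|B_{r_h}|\ge n/4^{h+1}$ and $r_0<r_1<r_2<r_3\le r^*$. Each of the three sets $B_{r_{h-1}}\setminus B_{r_h}$ has size at least $n/128$.

For $u$ in these sets, let $e(u)$ be the least $r$ with $u\notin B_r$. In two of the three sets, the bit $\pi_{e(u)}$ has the same majority value. Let $S_1,S_2$ be the corresponding majority subsets, with $S_1$ from the earlier set, and let $S_3=B_{r_3}$. All have size at least $n/256$.

Property 2 gives an edge $U\cup\{w\}$ with $w\in S_4$, where $U$ consists of $u_1\in S_1$, $u_2\in S_2$ and $k-3$ vertices of $S_3$. The set $U$ lies on one side, and $s(U)=e(u_1)$, $t(U)=e(u_2)$. Hence $w_{s(U)}=w_{t(U)}$, so $U\cup\{w\}$ is not an edge of $H$. This contradiction shows that $\gamma(F)\ge1/4$. ∎
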